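# Scott's problem on standard systems is equivalent to the continuum hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Scott's problem asks whether every Scott set is the standard system of a model of Peano arithmetic. The answer is yes for countable Scott sets (Scott, 1962) and for those of size $\aleph_1$ (Knight and Nadel, 1982). We construct arithmetically closed counterexamples of every size $\kappa$ with $\aleph_2\le\kappa\le 2^{\aleph_0}$. Thus a positive answer is equivalent to the continuum hypothesis. The same equivalence holds for models of any consistent extension of ZF, and for Enayat's condensable models. We also prove in ZFC that Ehrenfeucht's lemma fails for models of size $\aleph_1$.

## 1. Introduction

We work in ZFC and identify subsets of $\omega$ with elements of $2^\omega$, called *reals*. An element $a$ of a nonstandard model $M\models\mathrm{PA}$ *codes* the real formed by its binary digits in the standard positions. The *standard system* $\mathrm{SSy}(M)$ is the set of coded reals. Equivalently, it is the set of traces on $\omega$ of parametrically definable subsets of $M$. The standard system of an $\omega$-nonstandard model of ZF is that of its arithmetic.

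Standard systems have been a basic invariant of nonstandard models since Friedman's work on self-embeddings [Fr]. For example, Enayat [En2] shows that a countable condensable model of ZF is determined by its well-founded part, its infinitary theory, and the coded subsets of its well-founded part. For $\omega$-nonstandard models these data reduce to the first-order theory and the standard system. This paper concerns the values that the standard system can take when countability is dropped.

A *Scott set* is a nonempty set of reals that is closed under join and Turing reducibility and contains a path through each infinite binary tree that it contains. Every standard system is a Scott set. The converse is a long-standing problem of the subject; see [KS, Gi, Wa].

> **Scott's problem.** Is every Scott set the standard system of a nonstandard model of PA?

### Previous results

- Scott [Sc] proved that the answer is yes for countable Scott sets.
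- Knight and Nadel [KN] extended this to size $\aleph_1$. So the answer is yes under the continuum hypothesis (CH).
- Building on work of Engström, Gitman [Gi] proved from the Proper Forcing Axiom that an arithmetically closed Scott set $\mathfrak X$ is a standard system if $\mathfrak X/\mathrm{Fin}$ is a proper forcing.
- Dolich, Knight, Lange and Marker [DKLM] solved the analogous problems for real closed fields and Presburger arithmetic positively.
- Wang [Wa] constructed nontrivial standard systems of size continuum and obtained a partial positive result under Martin's Axiom.

To my knowledge, no counterexample was known under any set-theoretic hypothesis.

### New results

**Theorem A.** *The following are equivalent.*

1. *CH.*
2. *Every Scott set is the standard system of a nonstandard model of PA.*
3. *Every arithmetically closed Scott set is the standard system of a nonstandard model of PA.*

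*There is a counterexample to (3) of every cardinality $\kappa$ with $\aleph_2\le\kappa\le2^{\aleph_0}$.*

In particular, if ZFC is consistent then Scott's problem is independent of it. Since the Proper Forcing Axiom refutes CH, properness cannot be dropped from Gitman's theorem.

Adding countably many Borel closure operations to the definition of a Scott set does not help. Call a countable set $\mathcal F$ of functions $(2^\omega)^k\to2^\omega$, of various arities $k\geq1$, a *closure family* if:

- **(F1)** $\mathcal F$ contains all arithmetically definable functions, including the projections, and is closed under composition.
- **(F2)** $\Phi\circ\pi$ is Baire measurable whenever $\Phi\in\mathcal F$ and $\pi$ is a continuous map from a Polish space into the domain of $\Phi$.

Every countable set of Borel functions is contained in a closure family. Given $\mathcal F$ and a nonempty $I\subseteq2^\omega$, put
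$$\mathrm{cl}(I)=\{\Phi(x_1,\dots,x_k):\Phi\in\mathcal F,\ x_1,\dots,x_k\in I\}.$$
This set contains $I$ and has cardinality $|I|+\aleph_0$. It is arithmetically closed, and hence is a Scott set.

**Theorem B.** *For every closure family there is a nonempty perfect set $P\subseteq2^\omega$ such that $\mathrm{cl}(P)$ is $F_\sigma$ and, for every nonstandard $N\models\mathrm{PA}$,*
$$\mathrm{SSy}(N)\subseteq\mathrm{cl}(P)\quad\Longrightarrow\quad|P\cap\mathrm{SSy}(N)|\le\aleph_1.$$
*For nonempty $I\subseteq P$, the Scott set $\mathrm{cl}(I)$ is a standard system if and only if $|I|\le\aleph_1$.*

So there is an $F_\sigma$ Scott set that is a standard system exactly when CH holds.

*Ehrenfeucht's lemma* concerns a countable nonstandard $M\models\mathrm{PA}$ and a Scott set $\mathfrak X\supseteq\mathrm{SSy}(M)$. It says that for each $x\in\mathfrak X$ there is a countable $N\succeq M$ with $x\in\mathrm{SSy}(N)\subseteq\mathfrak X$. Gitman [Gi] proposed its extension to models of size $\aleph_1$, the *$\omega_2$-Ehrenfeucht principle*, as a route to Scott's problem. That principle is false, whether or not CH holds.

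**Theorem C.** *Let $T$ be a consistent extension of PA. There are a model $M\models T$ and an arithmetically closed Scott set $\mathfrak X\supseteq\mathrm{SSy}(M)$, both of size $\aleph_1$, and a real $x\in\mathfrak X$, such that no $N\succeq M$ satisfies $x\in\mathrm{SSy}(N)\subseteq\mathfrak X$.*

Following [En2], an $\omega$-nonstandard model $\mathcal M\models\mathrm{ZF}$ is *cofinally condensable* if $\mathcal M\cong (V_\alpha,\in)^{\mathcal M}\prec\mathcal M$ for unboundedly many ordinals $\alpha$ of $\mathcal M$.

**Theorem D.** *Let $T$ be a consistent extension of ZF in the language $\{\in\}$. The following are equivalent.*

1. *CH.*
2. *Every Scott set $\mathfrak X$ with $T\in\mathfrak X$ is the standard system of an $\omega$-nonstandard model of $T$.*
3. *Every Scott set $\mathfrak X$ with $T\in\mathfrak X$ is the standard system of a cofinally condensable $\omega$-nonstandard model of $T$.*

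### The method and its sources

Each member of $P$ is a binary matrix with labelled rows. When two members give row $n$ the same label, their $n$-th rows are eventually equal or eventually complementary. A model that codes both matrices also codes their columns at a small nonstandard position, and these two columns record which alternative holds.

A category argument shows that one of the two columns must then depend on the *other* matrix. But each real in $\mathrm{cl}(P)$ depends on only finitely many matrices. Together these facts allow a model to code at most $\aleph_1$ members of $P$.

The category argument adapts Sierpiński's proof that nonprincipal ultrafilters lack the Baire property. The counting is in the spirit of the Sierpiński–Kuratowski free set arguments and of Erdős and Kakutani [EK]. Wehrung's use of free sets to obstruct a representation problem at $\aleph_2$ [We] suggested this approach. Enayat [En1] and Shelah [Sh] earlier constructed arithmetically closed families that carry no suitably definable ultrafilter, and Step 1 of Proposition 6 is an obstruction of that kind. I was also guided by my recollection of Glazer's announcement that no Borel model of arithmetic has standard system $2^\omega$. None of these results is used in the proofs.

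## 2. Results we use

A subset of a Polish space with the Baire property is either meager or comeager in some nonempty open set. A Baire measurable map between Polish spaces has a continuous restriction to some comeager set. Both facts are in [Ke, §8]. We also use the following three theorems.

**Kuratowski–Ulam** [Ke, 8.41]. If $Y,Z$ are Polish and $S\subseteq Z\times Y$ is meager (respectively comeager), then the section $S_z$ is meager (respectively comeager) for comeager many $z\in Z$.

**Mycielski** [Ke, 19.1]. Let $W$ be a nonempty perfect Polish space, and let $R_i\subseteq W^{k_i}$ be comeager for each $i\in\omega$. There is a Cantor set $K\subseteq W$ such that, for every $i$, every $k_i$-tuple of distinct elements of $K$ belongs to $R_i$.

**Scott–Knight–Nadel** [Sc, KN]. Let $\mathfrak X$ be a Scott set of size at most $\aleph_1$, and let $T\in\mathfrak X$ be a consistent extension of PA in the language of arithmetic. Then $\mathfrak X=\mathrm{SSy}(M)$ for some nonstandard $M\models T$ of size at most $\aleph_1$.

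The last statement follows from its countable case by iterating Ehrenfeucht's lemma; see [Gi, §1] and [Wa, §2].

## 3. The perfect set

Fix a closure family $\mathcal F$. Write $\oplus$ for addition modulo 2. For $r\in2^\omega$, let $r\oplus0=r$, and let $r\oplus1$ be the bitwise complement of $r$. For $\sigma\in2^{<\omega}$, let $\sigma*r$ be the result of overwriting the first $|\sigma|$ bits of $r$ by $\sigma$.

### Arrays

An *array* is a sequence
$$x=\langle(m_n,h_n,q_n):n\in\omega\rangle\in(\omega\times\omega\times2^\omega)^\omega.$$
Its $n$-th *row* has *label* $m_n$, *threshold* $h_n$ and *content* $q_n$. We regard $x$ as a real by coding, in a fixed primitive recursive way, the relation and the function
$$L=\{(n,m_n,h_n):n\in\omega\},\qquad Q(n,s)=q_n(s).$$
This coding is continuous and injective.

Two arrays $x,x'$ are *coherent* if, for each $n$ with $m_n=m'_n$, the bit $q_n(s)\oplus q'_n(s)$ is the same for all $s\ge\max(h_n,h'_n)$. Denote this bit by $\varepsilon_{x,x'}(n)$.

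A pair of reals $(y,y')$ *splits* the coherent pair $(x,x')$ if
$$y(n)\oplus y'(n)=\varepsilon_{x,x'}(n)\qquad\text{for every $n$ with }m_n=m'_n.$$

**Proposition 1.** *There is a nonempty perfect set $P$ of pairwise coherent arrays such that $\mathrm{cl}(P)$ is $F_\sigma$ and the following holds.*

> $(\ast)$ *If $x,x'\in P$ are distinct, $y\in\mathrm{cl}(P\setminus\{x'\})$ and $y'\in\mathrm{cl}(P\setminus\{x\})$, then $(y,y')$ does not split $(x,x')$.*

To prove this, we parametrize arrays by the Polish spaces
$$\mathbb B=(2^\omega)^{\omega\times\omega},\qquad W=(\omega\times2\times2^{<\omega})^\omega,$$
where $\omega\times2\times2^{<\omega}$ is discrete. For $b=(b_{n,m})\in\mathbb B$ and $w\in W$, define an array $x(b,w)$ row by row. If $w(n)=(m,e,\sigma)$, its $n$-th row is
$$\bigl(m,\ |\sigma|,\ \sigma*(b_{n,m}\oplus e)\bigr).$$

The map $(b,w)\mapsto x(b,w)$ is continuous. For fixed $b$ it is injective in $w$: the row determines $m$ and $\sigma$, and comparing its tail with $b_{n,m}$ determines $e$.

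For fixed $b$, any two arrays $x(b,u)$ and $x(b,v)$ are coherent. Indeed, if $u(n)=(m,e,\sigma)$ and $v(n)=(m,e',\sigma')$, then
$$\varepsilon_{x(b,u),x(b,v)}(n)=e\oplus e'.\tag{1}$$

**Lemma 2.** *There are no Baire measurable $\chi:2^\omega\to2$ and comeager $C\subseteq2^\omega$ such that both of the following hold:*

- (a) *$\chi(r\oplus1)\ne\chi(r)$ for all $r\in C$.*
- (b) *$\chi(r)=\chi(r')$ whenever $r,r'\in C$ differ in only finitely many places.*

*Proof.* Suppose they exist. For some $\tau\in2^{<\omega}$, the function $\chi$ is constant on a comeager subset $H$ of the cylinder $[\tau]$. The map $f(r)=\tau*(r\oplus1)$ is a homeomorphism of $[\tau]$, and complementation is a homeomorphism of $2^\omega$. So there is $r$ with $r,f(r)\in H\cap C$ and $r\oplus1\in C$. By the choice of $H$ and by (b),
$$\chi(r)=\chi(f(r))=\chi(r\oplus1).$$
This contradicts (a). ∎

**Lemma 3.** *Let $k\ge0$, and let $\Phi,\Psi\in\mathcal F$ be $(k+1)$-ary. Let $S_{\Phi,\Psi}$ be the set of all $(b,u,v,w_1,\dots,w_k)\in\mathbb B\times W^{k+2}$ such that, with $\bar x=(x(b,w_1),\dots,x(b,w_k))$,*
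$$\bigl(\Phi(x(b,u),\bar x),\ \Psi(x(b,v),\bar x)\bigr)\quad\text{splits}\quad\bigl(x(b,u),x(b,v)\bigr).$$
*Then $S_{\Phi,\Psi}$ is meager.*

*Proof.* By (F2) and (1), the set $S=S_{\Phi,\Psi}$ has the Baire property. Suppose it is not meager. Then it is comeager in a nonempty basic open set $U$. Since $U$ restricts only finitely many coordinates, we can fix $n$ such that $U$ places no restriction on $u(n)$, on $v(n)$, on any $w_i(n)$, or on any $b_{n,m}$.

Let $U'\subseteq U$ be the nonempty open set on which $w_i(n)=(1,0,\varnothing)$ for all $i$, and on which $u(n)$ and $v(n)$ have first entry $0$. On $U'$ write
$$r=b_{n,0},\qquad u(n)=(0,e,\sigma),\qquad v(n)=(0,e',\sigma').$$
These coordinates identify $U'$ with
$$Z\times2^\omega\times(2\times2^{<\omega})^2,$$
where $Z$ is the nonempty Polish space of all the remaining coordinates, restricted as in $U'$.

By Kuratowski–Ulam, fix $z\in Z$ over which the section of $S\cap U'$ is comeager. The last factor is countable and discrete. Hence there is a comeager $C\subseteq2^\omega$ such that
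$$(z,r,e,\sigma,e',\sigma')\in S\quad\text{for all }r\in C\text{ and all }e,\sigma,e',\sigma'.\tag{2}$$

With $z$ fixed, the tuple $\bar x$ is fixed too. The $n$-th rows of its members use $b_{n,1}$, and their other rows use reals $b_{n',m}$ with $n'\neq n$, so no row uses $r$. Likewise, all rows of $x(b,u)$ and $x(b,v)$ other than the $n$-th are fixed.

Let $x_u[h,q]$ be the array with the fixed rows of $x(b,u)$ and with $n$-th row $(0,h,q)$. Define $x_v[h,q]$ in the same way. Put
$$\varphi(h,q)=\Phi(x_u[h,q],\bar x)(n),\qquad\chi(q)=\Psi(x_v[0,q],\bar x)(n).$$
The function $\chi$ is Baire measurable by (F2). Apply (1) and (2) at row $n$, with $e=0$ and $\sigma'=\varnothing$. This gives
$$\varphi(|\sigma|,\sigma*r)\oplus\chi(r\oplus e')=e'\qquad(r\in C,\ \sigma\in2^{<\omega},\ e'\in2).\tag{3}$$

Take $\sigma=\varnothing$ in (3), and compare $e'=0$ with $e'=1$. We obtain $\chi(r\oplus1)\ne\chi(r)$ for all $r\in C$.

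Next suppose that $r,r'\in C$ agree from position $h$ on. Take any $\sigma$ of length $h$, so that $\sigma*r=\sigma*r'$. Then (3) with $e'=0$ gives
$$\chi(r)=\varphi(h,\sigma*r)=\varphi(h,\sigma*r')=\chi(r').$$
Thus $\chi$ and $C$ contradict Lemma 2. ∎

*Proof of Proposition 1.* There are only countably many pairs $\Phi,\Psi\in\mathcal F$ of equal arity. By Lemma 3 and Kuratowski–Ulam, fix $b\in\mathbb B$ such that all the sections $(S_{\Phi,\Psi})_b$ are meager.

For each $k$-ary $\Phi\in\mathcal F$, use (F2) to fix a comeager $R_\Phi\subseteq W^k$ such that the map
$$\widehat\Phi(w_1,\dots,w_k)=\Phi(x(b,w_1),\dots,x(b,w_k))$$
has a continuous restriction to $R_\Phi$.

By Mycielski's theorem there is a Cantor set $K\subseteq W$ such that every tuple of distinct elements of $K$ lies outside each $(S_{\Phi,\Psi})_b$, and inside each $R_\Phi$, of the matching arity. Put
$$P=\{x(b,w):w\in K\}.$$
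This is a continuous injective image of $K$, so it is nonempty and perfect. Its members are pairwise coherent.

By (F1), $\mathcal F$ is closed under permuting variables, identifying variables and adding dummy variables. So $\mathrm{cl}(P)$ is the union, over $\Phi\in\mathcal F$, of the $\widehat\Phi$-images of the sets of injective tuples from $K$. Each such set of tuples is open in a power of $K$, hence $\sigma$-compact, and $\widehat\Phi$ is continuous on it. Therefore $\mathrm{cl}(P)$ is $F_\sigma$.

Finally, let $x,x',y,y'$ be as in $(\ast)$. Choose expressions for $y$ and $y'$ that witness their membership in the two closures. List without repetition, as $x_1,\dots,x_k$, the members of $P\setminus\{x,x'\}$ that occur in either expression. Then
$$y=\Phi(x,x_1,\dots,x_k),\qquad y'=\Psi(x',x_1,\dots,x_k)$$
for some $\Phi,\Psi\in\mathcal F$. The parameters in $K$ of $x,x',x_1,\dots,x_k$ are distinct, so their tuple lies outside $(S_{\Phi,\Psi})_b$. Hence $(y,y')$ does not split $(x,x')$. ∎

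Fix this set $P$ for the next section.

## 4. Models that code many arrays

Let $N\models\mathrm{PA}$ be nonstandard and let $a\in N$. Decoding the binary digits of $a$ inside $N$ gives a definable relation $L_a\subseteq N^3$ and a definable function $Q_a:N^2\to2$. If $a$ codes an array, these agree on standard arguments with the $L$ and $Q$ of that array.

For $c\in N$, define the *column*
$$\mathrm{col}(a,c)=\langle Q_a(n,c):n\in\omega\rangle.$$
It is the trace of a definable set, so it belongs to $\mathrm{SSy}(N)$. If $a$ and $c$ lie in a nonstandard $M\preceq N$, then it belongs to $\mathrm{SSy}(M)$.

Let $\theta(a,a',d)$ be the formula saying that for all $n,m,h,h',s,t<d$, if $L_a(n,m,h)$, $L_{a'}(n,m,h')$ and $s,t\ge\max(h,h')$, then
$$Q_a(n,s)\oplus Q_{a'}(n,s)=Q_a(n,t)\oplus Q_{a'}(n,t).$$

**Lemma 4.** *Suppose $a,a'\in N$ code coherent arrays $x,x'$.*

1. *$N\models\theta(a,a',d)$ for some nonstandard $d$.*
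2. *If $N\models\theta(a,a',d)$ and $c<d$ is nonstandard, then $(\mathrm{col}(a,c),\mathrm{col}(a',c))$ splits $(x,x')$.*

*Proof.* By coherence, $\theta(a,a',d)$ holds for every standard $d$. Overspill gives (1).

For (2), let $n\in\omega$ be such that $x$ and $x'$ give row $n$ the same label $m$. Let $h,h'$ be the two thresholds, and put $t=\max(h,h')$. All these numbers are standard, hence below $c$ and $d$. Applying $\theta$ with $s=c$ gives
$$Q_a(n,c)\oplus Q_{a'}(n,c)=Q_a(n,t)\oplus Q_{a'}(n,t)=\varepsilon_{x,x'}(n).\qquad∎$$

**Lemma 5.** *Let $d$ map an uncountable set $B$ into a linear order. Then $d$ is bounded below, in that order, on some infinite subset of $B$.*

*Proof.* Take a countably infinite $B_0\subseteq B$. If $\{x\in B:d(x)\ge d(x_0)\}$ is infinite for some $x_0\in B_0$, we are done. Otherwise the union of these sets is countable. For any $x\in B$ outside that union, $d(x)$ is a lower bound for $d$ on $B_0$. ∎

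**Proposition 6.** *Let $M\preceq N$ be nonstandard models of PA, and let $J\subseteq P$ be nonempty. Suppose that*
$$P\cap\mathrm{SSy}(M)\text{ is uncountable},\qquad\mathrm{SSy}(M)\subseteq\mathrm{cl}(J),\qquad\mathrm{SSy}(N)\subseteq\mathrm{cl}(P).$$
*Then $P\cap\mathrm{SSy}(N)\subseteq J$.*

*Proof.* Put $B=P\cap\mathrm{SSy}(M)$. For each $x\in B$, fix a code $a_x\in M$.

**Step 1. Below every nonstandard element of $N$ there is a nonstandard element of $M$.**

Suppose not. Since $M\setminus\omega$ has no least element, some nonstandard $c\in N$ lies strictly below all of $M\setminus\omega$.

For $x,x'\in B$, Lemma 4(1), applied in $M$, gives a nonstandard $d\in M$ satisfying $\theta(a_x,a_{x'},d)$. This formula also holds in $N$, and $c<d$. Write $y_x=\mathrm{col}(a_x,c)$. By Lemma 4(2),
$$(y_x,y_{x'})\text{ splits }(x,x')\qquad\text{for all }x,x'\in B.\tag{4}$$

Each $y_x$ belongs to $\mathrm{SSy}(N)\subseteq\mathrm{cl}(P)$. Choose a finite $G(x)\subseteq P$ with $y_x\in\mathrm{cl}(G(x))$. Fix a countably infinite $B_0\subseteq B$. Since $B$ is uncountable, we can choose
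$$x\in B\setminus\Bigl(B_0\cup\bigcup_{x'\in B_0}G(x')\Bigr),\qquad\text{and then}\qquad x'\in B_0\setminus G(x).$$
Now $x\ne x'$, $y_x\in\mathrm{cl}(P\setminus\{x'\})$ and $y_{x'}\in\mathrm{cl}(P\setminus\{x\})$. So (4) contradicts $(\ast)$.

**Step 2. No $x\in P\setminus J$ is coded in $N$.**

Suppose $a\in N$ codes such an $x$. For each $x'\in B\setminus\{x\}$, use Lemma 4(1) to choose $d(x')\in N\setminus\omega$ with
$$N\models\theta(a,a_{x'},d(x')).$$
Apply Lemma 5 to the linear order $N\setminus\omega$. It gives an infinite $B_1\subseteq B\setminus\{x\}$ on which $d$ has a nonstandard lower bound. By Step 1, there is a nonstandard $c\in M$ with $c<d(x')$ for all $x'\in B_1$.

Put $y=\mathrm{col}(a,c)$. Since $y\in\mathrm{SSy}(N)$, there is a finite $G\subseteq P$ with $y\in\mathrm{cl}(G)$. Choose $x'\in B_1\setminus G$. Then
$$y\in\mathrm{cl}(P\setminus\{x'\}).$$
Put $y'=\mathrm{col}(a_{x'},c)$. Both $a_{x'}$ and $c$ lie in $M$, so
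$$y'\in\mathrm{SSy}(M)\subseteq\mathrm{cl}(J)\subseteq\mathrm{cl}(P\setminus\{x\}).$$
But $(y,y')$ splits $(x,x')$ by Lemma 4(2). This contradicts $(\ast)$. ∎

## 5. Proofs of the theorems

**Proof of Theorem B.** Take $P$ from Proposition 1. Suppose that $\mathrm{SSy}(N)\subseteq\mathrm{cl}(P)$. We may assume that $P\cap\mathrm{SSy}(N)$ is uncountable.

By Löwenheim–Skolem, there is $M\preceq N$ of size $\aleph_1$ containing codes for $\aleph_1$ members of $P$. The set $\mathrm{SSy}(M)$ has size $\aleph_1$, and each of its members lies in the closure of a finite subset of $P$. So $\mathrm{SSy}(M)\subseteq\mathrm{cl}(J)$ for some $J\subseteq P$ with $|J|\le\aleph_1$. Proposition 6 gives $P\cap\mathrm{SSy}(N)\subseteq J$, which proves the first assertion.

Now let $I\subseteq P$ be nonempty. If $\mathrm{cl}(I)=\mathrm{SSy}(N)$, then $\mathrm{SSy}(N)\subseteq\mathrm{cl}(P)$ and $I\subseteq P\cap\mathrm{SSy}(N)$. Hence $|I|\le\aleph_1$. The converse is the Scott–Knight–Nadel theorem. ∎

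**Proof of Theorem A.** The implication (1)⇒(2) is the Scott–Knight–Nadel theorem, and (2)⇒(3) is trivial.

Let $\mathcal F$ consist of the arithmetically definable functions, and take $P$ from Theorem B. If $\aleph_2\le\kappa\le2^{\aleph_0}$, choose $I\subseteq P$ of size $\kappa$. Then $\mathrm{cl}(I)$ is an arithmetically closed Scott set of size $\kappa$ that is not a standard system. This proves the last assertion, and hence (3)⇒(1). ∎

**Proof of Theorem C.** Choose a closure family containing the constant function with value $T$, and take $P$ from Proposition 1. Choose $x\in P$ and a set $J\subseteq P\setminus\{x\}$ of size $\aleph_1$.

By the Scott–Knight–Nadel theorem, there is $M\models T$ of size $\aleph_1$ with $\mathrm{SSy}(M)=\mathrm{cl}(J)$. Put $\mathfrak X=\mathrm{cl}(J\cup\{x\})$. If $N\succeq M$ and $\mathrm{SSy}(N)\subseteq\mathfrak X$, then Proposition 6 gives $x\notin\mathrm{SSy}(N)$. ∎

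**Proof of Theorem D.** The implication (3)⇒(2) is trivial.

For (2)⇒(1), suppose CH fails. Apply Theorem B to a closure family containing the constant function with value $T$. This gives a Scott set that contains $T$ and is not the standard system of any nonstandard model of PA. The arithmetic of a model of ZF satisfies PA, so (2) fails.

For (1)⇒(3), we use a theorem of Barwise and Schlipf, as stated in [En2, Theorem 1.1]: *every countable recursively saturated model $\mathcal M$ of ZF satisfies $\mathcal M\cong(V_\alpha,\in)^{\mathcal M}\prec\mathcal M$ for unboundedly many $\alpha$.*

Add function symbols $\alpha(\cdot)$ and $j(\cdot,\cdot)$ to the language. Let $T^+$ consist of $T$ together with axioms saying that, for every $p$:

- $\alpha(p)$ is an ordinal and $p\in V_{\alpha(p)}$;
- $j(p,\cdot)$ is an $\in$-isomorphism from the universe onto $V_{\alpha(p)}$;
- $\psi$ is absolute between $V_{\alpha(p)}$ and the universe, with one axiom for each $\in$-formula $\psi$.

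The schemes of ZF are not extended to the new symbols. Every countable recursively saturated model of $T$ expands to a model of $T^+$, so $T^+$ is consistent. It is also computable from $T$.

Let $\mathfrak X$ be a Scott set with $T\in\mathfrak X$. The theory
$$T'=\mathrm{PA}+\{\mathrm{Con}(T_0):T_0\subseteq T^+\text{ finite}\}$$
is true in the standard model and belongs to $\mathfrak X$. By CH and the Scott–Knight–Nadel theorem, there is a nonstandard $M\models T'$ with $\mathrm{SSy}(M)=\mathfrak X$. Since $T^+$ is coded in $M$, overspill gives an $M$-finite theory that includes $T^+$ and is consistent according to $M$.

We now use the arithmetized completeness theorem [Ka, §13.2]: *a definable theory that is consistent according to $M\models\mathrm{PA}$ has a model that is definable in $M$ together with its satisfaction relation.* This gives an $M$-definable model $\mathcal K\models T^+$.

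Recursion in $M$ sends each $i\in M$ to the $i$-th natural number of $\mathcal K$. Induction in $M$ shows that this map is an isomorphism onto an initial segment of the arithmetic of $\mathcal K$. End extensions of nonstandard models preserve standard systems. So $\mathcal K$ is $\omega$-nonstandard and has standard system $\mathfrak X$. By the axioms of $T^+$, its $\in$-reduct is a cofinally condensable model of $T$. ∎

## 6. How closed a counterexample can be

**Corollary 7.** *Assume projective determinacy and the failure of CH. Then there is a Scott set $\mathfrak X$ of size $\aleph_2$ that is not a standard system, although*
$$(\omega,\mathfrak X,+,\cdot,\in)\preceq(\omega,\mathcal P(\omega),+,\cdot,\in).$$

*Proof.* Projective determinacy implies that projective sets have the Baire property and that projective relations have projective uniformizations [Ke, §§38–39]. Choose a projective Skolem function for each formula $\exists y\,\psi(y,x_1,\dots,x_k)$ of second-order arithmetic, where $y$ and the $x_i$ range over reals. Together with the arithmetically definable functions, these generate a countable family of projective functions under composition. It is a closure family.

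Take $P$ from Theorem B and $I\subseteq P$ of size $\aleph_2$. Then $\mathfrak X=\mathrm{cl}(I)$ is not a standard system, and it is elementary by the Tarski–Vaught test. ∎

By contrast, the reals of an $\omega$-model of ZFC always form a standard system: take a nonprincipal ultrapower of $\mathbb N$ over $\omega$ inside that model.
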